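# Codes on the Tsfasman–Vlăduţ–Zink bound in quasi-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every square prime power $q$, we show that algebraic geometry codes of length $N$ attaining the Tsfasman–Vlăduţ–Zink bound over $\mathbb F_q$ can be constructed and systematically encoded in total deterministic time $N\log^{2+o(1)}N$. The previous bounds for such codes were roughly cubic for construction and quadratic for encoding. The codes can be list decoded almost up to the Johnson radius in quasi-quadratic time. Over all other non-prime fields, we obtain quasi-linear encoding circuits at the Bassa–Beelen–Garcia–Stichtenoth bound. The method extends the additive FFT of Lin, Al-Naffouri, Chung and Han to asymptotically good Artin–Schreier towers.

## 1. Introduction

Let $q=\ell^2$ be a fixed prime power. Tsfasman, Vlăduţ and Zink [TVZ] showed that there are arbitrarily long codes over $\mathbb F_q$ whose rate $R$ and relative distance $\delta$ satisfy, in the limit,

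$$R+\delta\ \ge\ 1-\frac1{\ell-1}. \tag{1}$$

For $q\ge49$ this beats the Gilbert–Varshamov (GV) bound on an interval of rates. Garcia and Stichtenoth [GS] gave explicit curves that achieve (1). We settle the question of whether codes satisfying (1) can be built and encoded in quasi-linear time, as Reed–Solomon codes can.

### Previous results

To our knowledge, the best previous results are the following.

- **Codes attaining (1).** Shum, Aleshnikov, Kumar, Stichtenoth and Deolalikar [SAKSD] compute a generator matrix in time $O(N^3\log^3N)$. Encoding then takes time $O(N^2)$. Over a fixed field, general fast decoders [BRS] take time about $N^\omega$, where $\omega$ is the matrix multiplication exponent.
- **Subquadratic encoding of weaker codes.** For each integer $\kappa\ge2$, Narayanan and Weidner [NW] encode in time $N^{1+(\omega-2)/\kappa+o(1)}$, after preprocessing in time $O(N^{3/\kappa}\log^3N)$. They replace $1/(\ell-1)$ in (1) by $(\kappa\ell+\kappa-1)/(\ell^2-\ell)$, which is more than twice as large. Taking $\kappa=2$ and the recent bound $\omega\le9/4$ [OAI, DLSW] gives time $N^{9/8+o(1)}$, for codes that beat GV when $q\ge19^2$. The loss in (1) does not depend on $\omega$.
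- **Quasi-linear circuits for weaker codes.** Couveignes and Gasnier [CG] use unramified abelian covers. They obtain codes that beat GV over large fields, with quasi-linear encoding circuits and quasi-quadratic decoders. They do not reach (1), and they do not construct the circuits in quasi-linear time.
- **Growing alphabets.** Li, Liu, Ma, Wan and Xing [LLMWX] encode with $O(N\log N)$ field operations on certain plane curves and on the Hermitian tower. M. Li [Li] gives decoders in this setting. In these families $q$ grows with $N$.

### New results

Implied constants depend on $q$, and on $\varepsilon$ where it occurs. Time counts field operations and operations on $O(\log N)$-bit indices. Let $\mathsf M(w)=w\log w\log\log w$, which bounds the cost of multiplying polynomials of degree $w$ up to a constant [CK]. Put

$$\mathsf T(N)=N\log N\cdot \mathsf M(\log N)=N\log^{2+o(1)}N .$$

Let $F_n$ be the $n$-th Garcia–Stichtenoth function field over $\mathbb F_{\ell^2}$. Let $g$ be its genus, and let $S$ be its standard set of $N=(\ell-1)\ell^{n+1}$ rational places (see Section 3).

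**Theorem 1.** For each $A\subseteq S$ of size $K\ge1$ there is a linear $[N,K,d]$ code $\mathcal C_A$, systematic on $A$, with

$$d\ \ge\ N-K-g+1\ >\ N-K-\frac N{\ell-1}.$$

A deterministic algorithm, given only $n$, $A$ and a message, outputs the codeword in time $O(\mathsf T(N))$. On a word RAM with $\Theta(\log N)$-bit words, the time can be reduced to $O(N\log N)$.

The time includes all preprocessing. In particular, a generator matrix can be written down in time $N^2\log^{2+o(1)}N$.

**Theorem 2.** Let $\theta=K/N+1/(\ell-1)<1$ and fix $\varepsilon>0$. A randomized algorithm lists all words of $\mathcal C_A$ within distance $(1-\sqrt\theta-\varepsilon)N$ of a given word. It runs in expected time $N^2\log^{O(1)}N$ and fails with probability at most $1/N$.

At a fixed rate and for small $\varepsilon$, this radius exceeds $(1-\theta)N/2$, which is half the distance promised by (1).

**Theorem 3.** Let $q=p^{2m+1}$ with $p$ prime and $m\ge1$. For infinitely many $N$ and all $1\le K\le N$, there is a systematic $[N,K,d]$ code over $\mathbb F_q$ with an encoding circuit of size $O(\mathsf T(N))$ and

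$$\frac{K+d}N\ \ge\ 1-\frac12\Big(\frac1{p^m-1}+\frac1{p^{m+1}-1}\Big).$$

By the comparison with GV in [BBGS2], Theorems 1 and 3 give quasi-linear encoding circuits beyond the GV bound for every non-prime $q\ge49$ other than $125$.

The codes $\mathcal C_A$ use special divisors. The last theorem treats arbitrary divisors of large enough degree, including those of the usual one-point codes.

**Theorem 4.** Let $G$ be any divisor of $F_n$ with support outside $S$ and $6g\le\deg G<N$. The code obtained by evaluating $L(G)$ on $S$ has an encoding circuit of size $O(\mathsf T(N)\log N)$.

### The idea

The transform of [LCH, LAH] uses subspace polynomials, which satisfy $s_{j+1}=s_j^2-s_j(v_j)s_j$. They generate a tower of Artin–Schreier extensions, and each generator changes only by constants along the fibres of its own step. In the basis of products of the generators, evaluation therefore factors into butterflies. In [LAH], inverse and forward transforms are combined into a systematic encoder.

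The Garcia–Stichtenoth tower has generators of the same kind. However, their products accumulate too many poles, and this destroys the distance. We modify the generators so that all avoidable poles lie *at the evaluation points themselves*. We then run the butterflies on short Laurent series instead of values. The poles created at one level are cancelled by the recursive calls at the level below. The equations are triangular, so no extra calls are needed, and the series grow by only $O(1)$ terms per level.

Pole cancellation in this tower also underlies [SAKSD], where it is applied to individual basis functions. The divisors that arise here are related to the Galois-module results of [Kö] and [CG], which we do not use.

We follow [Sti] for function fields. A finite set of places is identified with the sum of its elements, and $\operatorname{Con}$ denotes the pullback of divisors.

## 2. The transform

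Let $k$ be a finite field. Let $F_0\subset\dots\subset F_n$ be function fields over $k$ with $[F_i:F_{i-1}]=\ell\ge2$. Let $S_0$ be a nonempty set of rational places of $F_0$ that split completely in $F_n$, and let $S_i$ be the set of places of $F_i$ above $S_0$.

Choose a local parameter at each place of $S_0$. It remains a local parameter at every place above that one. We denote all these parameters by $t$. Put

$$\mathbb A_i=k((t))^{S_i},\qquad \mathbb O_i=k[[t]]^{S_i}.$$

Laurent expansion embeds $F_i$ in the ring $\mathbb A_i$. Repeating entries along the fibres of $S_i\to S_{i-1}$ embeds $\mathbb A_{i-1}$ in $\mathbb A_i$, and these embeddings are compatible. The *principal part* of $u\in\mathbb A_i$ is its class modulo $\mathbb O_i$.

Suppose we have an integer $c\ge0$ and the following data.

**(A)** A $k$-subspace $V_0\subset F_0$ with $\mathbb A_0=V_0\oplus\mathbb O_0$.

**(B)** For each $i\ge1$, a function $z_i\in F_i$ whose expansion has the form $z_i=y_i+\eta_i$. Here $y_i\in k^{S_i}$ is injective on each fibre of $S_i\to S_{i-1}$, and $\eta_i\in t^{-c}\mathbb O_{i-1}$.

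Define

$$V_i=V_{i-1}+V_{i-1}z_i+\dots+V_{i-1}z_i^{\ell-1}.$$

The product basis of [LCH, LAH] is the case $\ell=2$, $z_i=s_{n-i}(x)$, $c=0$. In this section, implied constants may depend on $\ell$, $c$ and $|S_0|$.

**Proposition 5.**

1. We have $\mathbb A_i=V_i\oplus\mathbb O_i$. Write $\Pi_i$ for the projection onto $V_i$, so that $\Pi_iu$ is the unique element of $V_i$ with the same principal part as $u$.
2. Let $a,b\ge0$ with $a+b\ge1$, and put $W=a+b+c(\ell-1)i$. Suppose we are given
   - $y_j$ and $t^c\eta_j \bmod t^{\,a+b+c(\ell-1)(i-j+1)}$ for $1\le j\le i$, and
   - the matrix of $\Pi_0:t^{-W}\mathbb O_0/\mathbb O_0\to t^{-W}\mathbb O_0/t^W\mathbb O_0$.

   Then $\Pi_iu\bmod t^b$ can be computed from the principal part of $u\in t^{-a}\mathbb O_i$ in time
   $$O\big(\ell^i\,(i\,\mathsf M(W)+W^2)\big).$$
   The computation is a $k$-linear circuit in the coefficients of $u$.

*Proof.* We use induction on $i$. For $i=0$, part 1 is (A), and part 2 is a matrix–vector product. Let $i\ge1$, and drop the index from $y_i,\eta_i,z_i$.

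*Part 1.* On each fibre, the Vandermonde matrix of the values of $y$ is invertible over $k$. Hence

$$\mathbb A_i=\bigoplus_{m<\ell}\mathbb A_{i-1}y^m,\qquad t^e\mathbb O_i=\bigoplus_{m<\ell}t^e\mathbb O_{i-1}y^m\quad(e\in\mathbb Z).$$

Write $u=\sum_m u_my^m$. For $f=\sum_{j<\ell}f_jz^j$ with $f_j\in V_{i-1}$, the binomial theorem gives

$$f=\sum_{m<\ell}(f_m+r_m)\,y^m,\qquad r_m=\sum_{m<j<\ell}\binom jm\eta^{\,j-m}f_j\in\mathbb A_{i-1}. \tag{2}$$

So $f-u\in\mathbb O_i$ if and only if $f_m+r_m-u_m\in\mathbb O_{i-1}$ for all $m$. By induction, this is equivalent to

$$f_m=\Pi_{i-1}(u_m-r_m),\qquad m=\ell-1,\dots,0. \tag{3}$$

Since $r_m$ involves only the $f_j$ with $j>m$, the system (3) has exactly one solution. This proves part 1.

*Part 2.* The algorithm computes the principal parts of the $u_m$, solves (3) by $\ell$ recursive calls, and returns (2). To track precision, put

$$a_m=a+c(\ell-1-m),\qquad b_m=b+cm,\qquad w=a_m+b_m=a+b+c(\ell-1).$$

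We claim that $f_m\in t^{-a_m}\mathbb O_{i-1}$ and that we obtain it modulo $t^{b_m}$. Assume this for all $j>m$. In the product

$$t^{a_m}\eta^{\,j-m}f_j=(t^c\eta)^{j-m}\,(t^{a_j}f_j),$$

every factor on the right is a power series known modulo $t^w$. So $r_m$ lies in $t^{-a_m}\mathbb O_{i-1}$ and is known modulo $t^{b_m}$. Since $b_m\ge0$, we know the principal part of $u_m-r_m$. One recursive call with parameters $(a_m,b_m)$ now gives $f_m \bmod t^{b_m}$, proving the claim. The tables this call needs are among those assumed. Finally $b_m\ge b$, so (2) gives $f\bmod t^b$.

At level $j\ge1$ there are $\ell^{i-j}$ calls. Each performs $O(\ell^j)$ additions and multiplications of series with at most $W$ terms. In each multiplication, one factor is independent of $u$. At level $0$ there are $\ell^i$ calls, each of cost $O(W^2)$. Summing gives the bound. ∎

### From the transform to codes

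Let $D_i$ be a divisor of $F_i$ with support outside $S_i$. We say that $D_i$ *bounds* $V_i$ if $v_P(f)\ge-v_P(D_i)$ for all $f\in V_i$ and all $P\notin S_i$.

Let $\Delta_i$ be the part of the pole divisor of $z_i$ outside $S_i$. If $D_{i-1}$ bounds $V_{i-1}$, then

$$D_i=\operatorname{Con}(D_{i-1})+(\ell-1)\Delta_i \tag{4}$$

bounds $V_i$. The poles of $z_i$ on $S_i$ do not appear in (4), so they cost no distance.

Write $S=S_n$ and $N=|S|$, and let $g$ be the genus of $F_n$. Let $A\subseteq S$ have size $K\ge1$. For a message $\mathbf m\in k^A$, let $u\in\mathbb A_n$ have entry $\mathbf m_P/t$ at $P\in A$ and $0$ elsewhere. Put $f_{\mathbf m}=\Pi_nu$, and define the codeword

$$\Big(\big(t^{v_P(A)}f_{\mathbf m}\big)(P)\Big)_{P\in S}.$$

Its entry at $P\in A$ is $\mathbf m_P$, so the encoding is systematic. Call the resulting code $\mathcal C_A$. Encoding is one application of Proposition 5 with $a=b=1$. Given the tables, it costs $O(\mathsf T(N))$.

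**Lemma 6.** Suppose $D$ bounds $V_n$.

1. The code $\mathcal C_A$ has distance at least $N-K-\deg D$.
2. Suppose also that $\deg D=g-1$. Then, for every effective divisor $B$ supported on $S$, the map $\Pi_n$ is a bijection from the principal parts with pole divisor at most $B$ onto $L(D+B)$. In particular, $\mathcal C_A$ is the full algebraic geometry code of the divisor $D+A$.

*Proof.* Let $\mathbf m\ne0$, and suppose its codeword vanishes on $I\subseteq S$. Then $0\ne f_{\mathbf m}\in L(D+A-I)$, so $|I|\le\deg D+K$. This proves part 1.

The map in part 2 is injective and takes values in $L(D+B)$. For $B=aS$ with $a$ large, both spaces have dimension $aN$ by Riemann–Roch. Hence $L(D+aS)\subset V_n$ for all $a$. Every element of $V_n$ is the image of its own principal part, so the map is onto for every $B$. ∎

## 3. The Garcia–Stichtenoth tower

Let $k=\mathbb F_{\ell^2}$ and $\wp(X)=X^\ell+X$. On $k$, the map $\wp$ is the trace to $\mathbb F_\ell$. Let $\Omega$ be its kernel, and put $\Omega^*=\Omega\setminus\{0\}$ and $U=k\setminus\Omega$. Both $\Omega^*$ and $U$ are closed under inversion. The tower of [GS] is $F_i=k(x_0,\dots,x_i)$, where

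$$\wp(x_{j+1})=\frac{x_j^{\ell+1}}{\wp(x_j)}=\frac1{\wp(1/x_j)}. \tag{5}$$

### 3.1 Local structure

The splitting and ramification described here are due to [GS]. We include proofs because we need their precise form.

We use two standard facts about an extension $F(x)/F$ with $\wp(x)\in F$ [Sti, §3.7].

- If $x-w$ is regular at a place for some $w\in F$, then that place is unramified.
- If $\wp(x)$ has a simple pole at a place of $F$, then the extension has degree $\ell$. That place is totally ramified, with different exponent $2(\ell-1)$, and $x$ has a simple pole above it.

Applying the second fact repeatedly at the pole of $x_0$ shows that every step has degree $\ell$.

**Split places.** Suppose $x_j(P)\in U$. The right side of (5) then takes a value in $\mathbb F_\ell^*$, which has $\ell$ distinct preimages under $\wp$, all in $U$. So the set $S_0$ of places $x_0=\beta$, with $\beta\in U$, splits completely, and $|S_i|=(\ell-1)\ell^{i+1}$. A place of $S_i$ is specified by its values $(x_0(P),\dots,x_i(P))$. We take $t=x_0-x_0(P)$.

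Reading (5) backwards shows that $x_{j+1}(P)\in U$ implies $x_j(P)\in U$. Hence all zeros of $1-\wp(x_j)$ in $F_i$ lie in $S_i$. Differentiating (5) gives $dx_{j+1}=(x_j\wp(1/x_j))^{-2}dx_j$. So each $x_j-x_j(P)$ is a local parameter at $P\in S_i$, and the zeros of $1-\wp(x_j)$ are simple.

**Cusps.** A *cusp* is a place with $x_0(P)\in\Omega\cup\{\infty\}$. By (5), all zeros and poles of the $x_j$ are cusps. Moreover, $x_j(P)=0$ implies $x_{j+1}(P)\in\Omega$, and $x_j(P)\in\Omega^*\cup\{\infty\}$ implies $x_{j+1}(P)=\infty$.

The *type* of a cusp $P$ of $F_i$ is the least $\tau$ with $x_\tau(P)\ne0$, or $i+1$ if there is none. If $1\le\tau\le i$, then $\alpha=x_\tau(P)$ lies in $\Omega^*$. Write $v=v_P$. Whenever $v(x_j)>0$, we have $v(\wp(x_{j+1}))=\ell\,v(x_j)$. So for $\tau\ge1$,

$$0<v(x_0)\le v(x_1)\le\dots\le v(x_{\tau-1})\le v(x_\tau-\alpha), \tag{6}$$

where the last term is omitted if $\tau=i+1$. In local computations, $O(w)$ denotes a function of valuation at least $v(w)$.

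**Lemma 7.** Let $i\ge1$, and let $\Delta_i$ be the set of cusps of $F_i$ of type $\tau<i/2$.

1. At a cusp of type $\tau$ with $i/2\le\tau<i$, we have $x_i=-\alpha^2/x_{2\tau-i}+O(1)$.
2. The places of $\Delta_i$ are totally ramified over $F_{i-1}$, have different exponent $2(\ell-1)$, and are simple poles of $x_i$. All other places are unramified.

*Proof.* Put $\nu=-\alpha^2=\alpha^{\ell+1}\in\mathbb F_\ell$. We show by induction that $x_{\tau+j}-\nu/x_{\tau-j}$ is regular for $1\le j\le i-\tau$. A function is regular as soon as its image under $\wp$ is.

Since $v(\wp(x_\tau))=v(x_\tau-\alpha)$, equation (5) gives

$$\wp(x_{\tau+1})=\nu/\wp(x_\tau)+O(1)=\wp(\nu/x_{\tau-1})+O(1).$$

This is the case $j=1$. For the inductive step, note that $1/\wp(w)=1/w+O(1)$ whenever $v(w)>0$. Apply this to $w=1/x_{\tau+j}$ and to $w=x_{\tau-j}$. With (5), it gives

$$\wp\big(x_{\tau+j+1}-\nu/x_{\tau-j-1}\big)=x_{\tau+j}-\nu/x_{\tau-j}+O(1).$$

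This proves part 1.

At a place outside $\Delta_i$, either $x_i$ is regular or part 1 applies. So the place is unramified.

Now let $P\in\Delta_i$ have type $\tau$. We claim that $1/\wp(1/x_{2\tau})$ has a simple pole at the place of $F_{2\tau}$ below $P$. For $\tau=0$ this is immediate. For $\tau\ge1$, that place is unramified over $F_0$ by the previous paragraph. So $x_0$ is a local parameter there, and $x_{2\tau}$ has a simple pole by part 1. The claim follows. The second standard fact now applies successively to steps $2\tau+1,\dots,i$. ∎

**The divisors.** Let $P_\infty$ be the pole of $x_0$ in $F_0$. Put $D_0=-P_\infty$, and define $D_i$ by (4) with the sets $\Delta_i$ of Lemma 7. The Hurwitz formula for the genera reads $g_i-1=\ell(g_{i-1}-1)+(\ell-1)\deg\Delta_i$. Therefore

$$\deg D_i=g_i-1. \tag{7}$$

Put

$$\mu=\frac{\wp(x_0)}{1-\wp(x_0)}.$$

In $F_i$, this function has $\ell^{i+1}$ poles, all simple and all in $S_i$. Its zero divisor $Z_i$ is supported on cusps. Let $C_i$ be the sum of all cusps of $F_i$. We have $D_0=Z_0-C_0$ and $\operatorname{Con}(C_{i-1})=C_i+(\ell-1)\Delta_i$. By induction and (7),

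$$D_i=Z_i-C_i,\qquad\text{and hence}\qquad g_i\le\ell^{i+1}. \tag{8}$$

### 3.2 Moving the poles

By Lemma 7, each pole of $x_i$ outside $\Delta_i$ can be removed locally by subtracting a function from $F_{i-1}$. The following formula removes all of them at once, at the price of new poles on $S_i$. Define

$$\Psi(X)=\frac{-X^2}{1-\wp(X)},\qquad \Phi(X)=\frac{1+X^{\ell-1}}{1-\wp(X)},$$

$$H_i=\sum_{i/2\le s<i}\ \frac{\Psi(x_s)}{x_{2s-i}}\prod_{2s-i<j<s}\Phi(x_j)\ \in F_{i-1}. \tag{9}$$

**Lemma 8.** We have $H_i\in t^{-i}\mathbb O_{i-1}$. Outside $S_i$, the pole divisor of $x_i-H_i$ is $\Delta_i$.

*Proof.* On $S_{i-1}$, the $x_j$ are units, and each factor $\Psi(x_s)$ or $\Phi(x_j)$ has at most a simple pole. Each term has at most $i$ such factors. This proves the first claim.

Let $P\notin S_i$. The functions $\Psi$ and $\Phi$ are regular at $\infty$, and $1-\wp(x_j)$ does not vanish at $P$. So all $\Psi(x_j)$ and $\Phi(x_j)$ are regular at $P$.

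Consider the term with index $s$, and put $r=2s-i$. It is regular unless $x_r(P)=0$, that is, unless $P$ is a cusp of type $\tau>r$. In that event we use (6) in three cases.

- If $r<\tau<s$, the term contains the factor $\Phi(x_\tau)$. Since $\Phi(\alpha)=0$, this factor is $O(x_r)$, and the term is regular.
- If $\tau>s$, then $\Psi(x_s)=O(x_r)$ because $\Psi(0)=0$. Again the term is regular.
- If $\tau=s$, then $\Psi(x_s)=-\alpha^2+O(x_r)$, and each $\Phi(x_j)$ in the product is $1+O(x_r)$. So the term is $-\alpha^2/x_r+O(1)$.

Thus $H_i=-\alpha^2/x_{2\tau-i}+O(1)$ at cusps with $i/2\le\tau<i$, and $H_i$ is regular at every other $P\notin S_i$. The poles of $x_i$ are exactly the cusps of type $\tau<i$. Lemma 7 completes the proof. ∎

We now use the transform itself to reduce the new poles to order one. Let $V_0$ be the span of the functions $(x_0-\beta)^{-e}$ with $\beta\in U$ and $e\ge1$. It satisfies (A) by partial fractions, and $D_0$ bounds it. Once $V_{i-1}$ and $\Pi_{i-1}$ are defined, put

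$$h_i=H_i-\mu\,\Pi_{i-1}(H_i/\mu)\in F_{i-1},\qquad z_i=x_i-h_i. \tag{10}$$

**Lemma 9.** The functions $z_i$ satisfy (B) with $c=1$, and $D_i$ bounds $V_i$.

*Proof.* Assume the lemma below level $i$. By the definition of $\Pi_{i-1}$, we have $h_i/\mu\in\mathbb O_{i-1}$. Hence $h_i\in t^{-1}\mathbb O_{i-1}$.

The expansions of $x_i$ along a fibre are the $\ell$ roots of one equation (5), so they differ by distinct constants. Thus $x_i=y_i+\xi_i$, where $y_i=(x_i(P))_{P\in S_i}$ is injective on fibres and $\xi_i\in t\,\mathbb O_{i-1}$. So (B) holds with $\eta_i=\xi_i-h_i$.

By (8), the functions in $\mu V_{i-1}$ have no poles outside $S_{i-1}$. By Lemma 8, the pole divisor of $z_i$ outside $S_i$ is therefore $\Delta_i$. Now (4) applies. ∎

### 3.3 Computing the tables

**Lemma 10.** Fix a constant $w$. The tables that Proposition 5 needs at level $n$, for all $a+b\le w$, can be computed deterministically in time $O(\mathsf T(N))$.

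*Proof.* Put $w_i=w+(n+\ell)(n-i+1)$. For $i=1,\dots,n$ in turn, we compute $y_i$ and $\eta_i\bmod t^{w_i}$. This is enough for the final application, since $w_i\ge w+(\ell-1)(n-i+1)$. Every precision used below is $O(n^2)$, so the matrix of $\Pi_0$ takes time $n^{O(1)}$ to compute. Stage $i$ has two steps.

*Step 1: expand $x_i$ and $H_i$.* We pass through the levels $s=0,\dots,i$ and compute $x_s\bmod t^{w_i+n+1}$ at each place of $S_s$. Equation (5) gives $\wp(x_s)=\sum d_mt^m$ from $x_{s-1}$. The coefficients of $x_s=\sum c_mt^m$ are then $c_0=x_s(P)$ and

$$c_m=d_m-c_{m/\ell}^{\,\ell}\qquad(m\ge1),$$

where the last term is absent unless $\ell\mid m$. No precision is lost.

Along the way we store $\Theta_s=\prod_{j\le s}\Phi(x_j)$. The term of (9) with index $s$ is $\Psi(x_s)\Theta_{s-1}/(x_r\Theta_r)$, where $r=2s-i$, and it lies in $F_s$. So at each place of $S_s$, a bounded number of series operations produces $x_s$, $\Theta_s$ and the partial sum of (9) up to $s$, from data stored at the places below.

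The factors $x_j$, $1+x_j^{\ell-1}$ and $1-\wp(x_j)$ have valuation $0$ or $1$. Each term is therefore known to relative precision $w_i+n$, and hence modulo $t^{w_i}$. With schoolbook multiplication and division, Step 1 costs $O(\ell^iw_i^2)$.

*Step 2: evaluate (10).* Since $1/\mu\in\mathbb O_{i-1}$, we have $H_i/\mu\in t^{-n}\mathbb O_{i-1}$, and we know its principal part. Apply Proposition 5 at level $i-1$ with $a=n$ and $b=w_i+1$. For $j<i$, this needs $t\eta_j$ to precision

$$n+w_i+1+(\ell-1)(i-j)\ \le\ w_i+(n+\ell)(i-j)=w_j,$$

which is available. Multiplying by $\mu$ and subtracting gives $h_i$, and hence $\eta_i$, modulo $t^{w_i}$.

*Total cost.* Stage $i$ costs $O(\ell^i(n\,\mathsf M(w_i)+w_i^2))$. Put $m=n-i+1$. Then $w_i=O(mn)$ and $\mathsf M(w_i)=O(m^2\mathsf M(n))$. The total is

$$O\Big(\ell^n\,n\,\mathsf M(n)\sum_{m\ge1}m^2\ell^{-m}\Big)=O(\mathsf T(N)).\qquad∎$$

**Proof of Theorem 1.** Lemmas 6 and 9, with (7), give $d\ge N-K-g+1$. By (8), $g\le N/(\ell-1)$. Lemma 10 and Proposition 5 give the running time $O(\mathsf T(N))$.

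On a word RAM, cut each series into blocks of $\lfloor\frac14\log_qN\rfloor=\Theta(n)$ coefficients. Tables for adding and multiplying two blocks take time $o(N)$ to build. For series with $O(mn)$ terms, a sum or scalar multiple then costs $O(m)$, and a product costs $O(m^2)$. A schoolbook division, or an application of $\Pi_0$, consists of $O(mn)$ sums and scalar multiples, so it costs $O(m^2n)$.

Hence stage $i$ costs $O(\ell^inm^2)$, and the final encoding costs $O(\ell^nn)$. The sum is $O(N\log N)$. ∎

## 4. Decoding: proof of Theorem 2

We combine Guruswami–Sudan interpolation [GuS] with black-box linear algebra, which is also used for decoding in [NW, CG]. We find roots through a linearized multiple, an idea of Berlekamp, Rumsey and Solomon [BRuS].

We need the following result of Wiedemann and Kaltofen–Saunders [Wie, KS], also stated in [CG]. Consider a matrix over a fixed finite field with at most $M$ rows and columns. A uniformly random kernel vector can be sampled using an expected $M\log^{O(1)}M$ products of the matrix or its transpose with vectors, and $M^2\log^{O(1)}M$ further operations. Our matrices are given by linear circuits, so their transposes have the same cost up to a constant factor.

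**Setup.** Let $D=D_n$, and let $J\subseteq S$ be the pole divisor of $\mu$. Put $G=J+A$, so that $\deg G=\theta N$. By (8), $\phi_{\mathbf m}=\mu f_{\mathbf m}$ lies in $L(G)$.

Multiply coordinate $P$ of every word by the nonzero scalar $(t^{v_P(J)}\mu)(P)$. The codeword of $\mathbf m$ then has entries $(t^{v_P(G)}\phi_{\mathbf m})(P)$. Let $(r_P)$ be the rescaled received word. Put

$$s=\lceil3/\varepsilon\rceil,\qquad \lambda=\lfloor s/\sqrt\theta\rfloor,\qquad m=\lceil s\sqrt\theta\rceil+2 .$$

These are bounded in terms of $q$ and $\varepsilon$, because $1/(\ell-1)\le\theta<1$.

**Interpolation.** We seek a nonzero polynomial $Q(Y)=\sum_{j\le\lambda}Q_jY^j$ with

$$Q_j\in\mu L(D+(m-1)S)\subset L(mS).$$

By Lemma 6, each $Q_j$ is parametrized by $(m-1)N$ principal-part coefficients. Its expansions to any fixed precision can be computed from them in time $O(\mathsf T(N))$. We impose two families of linear conditions:

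1. $Q_j\in L(mS-jG)$ for each $j$. This is $j\theta N$ conditions.
2. For each $P\in S$, the polynomial $\sum_jt^{m-jv_P(G)}Q_jY^j\in k[[t]][Y]$ lies in the ideal $(t,Y-r_P)^s$. This is $s(s+1)/2$ conditions per place.

The total number of conditions, divided by $(\lambda+1)N$, is

$$\frac{\theta\lambda}2+\frac{s(s+1)}{2(\lambda+1)}\ \le\ \frac{s\sqrt\theta}2+\frac{(s+1)\sqrt\theta}2\ <\ m-1 .$$

So a nonzero solution exists. Each condition involves boundedly many expansion coefficients at one place. The matrix of the system can therefore be applied in time $O(\mathsf T(N))$, and we find $Q$ in expected time $N^2\log^{O(1)}N$.

Suppose the codeword of $\mathbf m$ agrees with $(r_P)$ on a set $I$ of size at least $(\sqrt\theta+\varepsilon)N$. The conditions give $Q(\phi_{\mathbf m})\in L(mS-sI)$. This divisor has negative degree, since $m<s\sqrt\theta+3\le s(\sqrt\theta+\varepsilon)$. Hence $Q(\phi_{\mathbf m})=0$.

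**Root finding.** Let $e=\deg Q$. If $e=0$, the list is empty. Otherwise, for $0\le j\le e$, let $\rho_j$ be the remainder of $Q_e^{\,q^e}Y^{q^j}$ modulo $Q$. Its coefficients are polynomials of bounded degree in $Q_0,\dots,Q_e$.

These $e+1$ remainders lie in a space of dimension $e$ over $F_n$. Take a maximal nonzero minor of their coefficient matrix, counting the empty minor as $1$. Cramer's rule gives a nontrivial relation $\sum_j c_j\rho_j=0$, in which each $c_j$ is zero or a minor up to sign. Therefore

$$\Lambda(Y)=\sum_{j\le e}c_jY^{q^j}$$

is a nonzero multiple of $Q$.

A function with no poles outside $S$ is zero if and only if all its expansions lie in $t\,k[[t]]$. Every minor, and also $\Lambda(\phi_{\mathbf m})$, is a polynomial of bounded degree in such functions, and their pole orders are bounded. Expansions to a fixed precision therefore suffice for all these computations and zero tests.

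The map $\mathbf m\mapsto\Lambda(\phi_{\mathbf m})\bmod t\,\mathbb O_n$ is $k$-linear. It has a linear circuit of size $O(\mathsf T(N))$, because taking a $q$-th power only replaces $t$ by $t^q$. Its kernel contains every message we seek. The kernel has dimension at most $e$, since $\Lambda$ has at most $q^e$ roots.

We sample $O(\log N)$ kernel vectors, which span the kernel with probability at least $1-1/N$. We encode the at most $q^\lambda=O(1)$ messages in their span and keep those within the required distance. ∎

## 5. Other towers: proof of Theorem 3

If we ask only for circuits, no explicit formula such as (9) is needed.

**Proposition 11.** Let $F_0\subset F_1\subset\cdots$ be function fields over a finite field of characteristic $p$, with every step Galois of degree $p$. Suppose a nonempty set $S_0$ of rational places splits completely in the tower. Put $N_i=|S_i|$ and $\gamma_i=(g_i-1)/N_i$, and suppose $\gamma=\lim\gamma_i<1$.

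Fix $\varepsilon>0$. For all large $n$ and all $1\le K\le N_n$, there is a systematic $[N_n,K,d]$ code with $K+d\ge(1-\gamma-\varepsilon)N_n$ and an encoding circuit of size $O(\mathsf T(N_n))$. The implied constant depends on the tower and on $\varepsilon$. If every ramified place in every step has different exponent $2(p-1)$, one can take $\varepsilon=0$.

*Proof.* By the Hurwitz formula,

$$\gamma_i-\gamma_{i-1}=\frac{\deg\operatorname{Diff}(F_i/F_{i-1})}{2N_i}\ \ge\ 0.$$

After discarding finitely many levels, we may assume that $N_0>g_0$ and, if $\varepsilon>0$, that $\gamma_0\ge\gamma-\varepsilon$.

*Condition (A).* Suppose a divisor $E$ of $F_0$ has degree $g_0-1+r$ and $\dim L(E)=r\ge1$. Then

$$\dim L(E-S_0)\le\max(0,\ g_0+r-N_0)<r.$$

So some $P\in S_0$ has $\dim L(E-P)=r-1$. Start with any divisor of degree $2g_0-1$, for which $r=g_0$, and repeat. We reach a divisor $D_0$ of degree $g_0-1$ with $L(D_0)=0$. Replace it by an equivalent divisor with support outside $S_0$.

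Put $V_0=\bigcup_aL(D_0+aS_0)$. Then $V_0\cap\mathbb O_0=L(D_0)=0$, while $\dim L(D_0+aS_0)\ge aN_0$. So (A) holds, and $D_0$ bounds $V_0$.

*Condition (B).* Write $F_i=F_{i-1}(x)$ with $x^p-x\in F_{i-1}$. By [Sti, Lemma 3.7.7 and Proposition 3.7.8], for each place $Q$ of $F_{i-1}$ there is $w_Q\in F_{i-1}$, zero for almost all $Q$, such that one of the following holds.

- $Q$ is unramified, and $x-w_Q$ is regular above $Q$.
- $Q$ is totally ramified, $x-w_Q$ has a pole of some order $m_Q$ above $Q$, and the different exponent is $(p-1)(m_Q+1)$.

The divisor $2S_{i-1}$ has degree greater than $2g_{i-1}-2$, so it is nonspecial. By the adelic form of Riemann–Roch [Sti, Theorem 1.5.4], there is $h\in F_{i-1}$ with $v_Q(h-w_Q)\ge0$ for all $Q\notin S_{i-1}$ and $v_Q(h-w_Q)\ge-2$ for all $Q\in S_{i-1}$.

Put $z_i=x-h$. Its expansions along a fibre have poles of order at most $2$ and differ by distinct elements of $\mathbb F_p$. So (B) holds with $\ell=p$ and $c=2$. Outside $S_i$, its only poles lie above the ramified places $Q$ and have orders $m_Q$.

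*The distance.* It follows that $(p-1)\deg\Delta_i\le\deg\operatorname{Diff}(F_i/F_{i-1})$. By (4),

$$\deg D_n/N_n\ \le\ \gamma_0+2(\gamma_n-\gamma_0)\ \le\ \gamma+\varepsilon.$$

If all $m_Q=1$, then $(p-1)\deg\Delta_i$ is exactly half the degree of the different, and $\deg D_n/N_n=\gamma_n\le\gamma$. Proposition 5 and Lemma 6 finish the proof. ∎

**Proof of Theorem 3.** Bassa, Beelen, Garcia and Stichtenoth [BBGS1, Theorem 1 and the genus estimate in §3] construct an infinite tower $E_1\subset E_2\subset\cdots$ over $\mathbb F_{p^{2m+1}}$ with these properties:

- Each $E_i/E_1$ is Galois, and a rational place of $E_1$ splits completely in the tower.
- Each $E_i/E_2$ is a $p$-extension in which every different exponent equals $2(e-1)$, where $e$ is the ramification index.
- $\dfrac{g(E_i)-1}{[E_i:E_1]}\le\dfrac12\Big(\dfrac1{p^m-1}+\dfrac1{p^{m+1}-1}\Big)$.

The last bound is less than $1$. Refine the tower above $E_2$ into Galois steps of degree $p$. In each step, every different exponent is at least $2(e-1)$. By transitivity of the different, strict inequality in any step would give strict inequality in some $E_i/E_2$. So equality holds in every step. Apply Proposition 11 with $\varepsilon=0$, taking $S_0$ to be the places of $E_2$ above the split place. ∎

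## 6. Other divisors: proof of Theorem 4

We return to the Garcia–Stichtenoth field $F_n$ and use the classical base-point-free pencil trick. Choose $A\subseteq S$ so that $E=D_n+A$ has degree $\deg G-2g$. Then $B=G-E$ has degree $2g$, so it has no base points.

Let $k'/k$ be an extension of degree $O(\log N)$ with $|k'|>2g$. A nonzero section $f_1$ of $B$ over $k'$ has at most $2g$ zeros. A vector space over $k'$ is not a union of $2g$ proper subspaces. So there is a section $f_2$ over $k'$ that vanishes at none of these zeros.

Over $k'$, the map

$$L(E)^2\to L(G),\qquad (u_1,u_2)\mapsto f_1u_1+f_2u_2,$$

has kernel $\{(f_2u,-f_1u):u\in L(E-B)\}$. Since $\deg(E-B)\ge2g$, Riemann–Roch shows that the image has dimension

$$2(\deg E+1-g)-(\deg E-\deg B+1-g)=\deg G+1-g=\dim L(G).$$

So the map is onto. Expanding $f_1$ and $f_2$ in a basis of $k'/k$ gives $O(\log N)$ functions $\psi_j\in L(B)$, defined over $k$, with $L(G)=\sum_j\psi_jL(E)$.

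For $u\in L(E)$ and $P\in S$, we have

$$(\psi_ju)(P)=(t^{-v_P(A)}\psi_j)(P)\cdot(t^{v_P(A)}u)(P).$$

By Lemma 6, the code of $G$ is therefore a sum of $O(\log N)$ coordinatewise multiples of $\mathcal C_A$. This gives a linear circuit of size $O(\mathsf T(N)\log N)$ whose image is the code. Keep a set of inputs whose images form a basis, and set the other inputs to zero. ∎

## 7. Remaining questions

Theorems 3 and 4 assert that small circuits exist. Only Theorem 1 also constructs its encoder in quasi-linear time. We do not obtain linear-size encoders or subquadratic decoders for codes attaining (1).
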